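\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\kbar}{{\overline{k}}}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Br}{Br}

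\begin{document}
\title[Brauer-Siegel for quadratic twists]{On the Brauer-Siegel ratio\\
for most quadratic twists of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an abelian variety over a global field, the regulator times the
order of the Tate-Shafarevich group is expected to be usually about
as large as the exponential differential height. Over function
fields this has been verified along various sparse, explicit
sequences. We show that for every tamely ramified abelian variety
over $\Fq(t)$, $q$ odd, the special $L$-value has the predicted size
for all but a proportion $O(q^{-\delta})$ of the quadratic twists.
Here $q$ is fixed as the height grows, and the constants depend only
on the dimension. For elliptic curves the resulting Brauer-Siegel
theorem is unconditional. The proof combines homological stability
for symmetric powers of arbitrary degree with a way of detecting
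zeros near the central point by long M\"obius sums.
\end{abstract}

\maketitle

\section{Introduction}
The Brauer-Siegel theorem compares the class number times the
regulator of a number field with the square root of its discriminant.
For an abelian variety $A$ over a global field, with $\sha(A)$ finite
and with exponential differential height $H(A)$, the corresponding
quantity is
$$\BS(A)=\frac{\log\left(\Reg(A)\,|\sha(A)|\right)}{\log H(A)}.$$
Hindry \cite{Hindry} suggested that $\BS(A)\to1$ as $H(A)\to\infty$ in
a fixed dimension. Over function fields, Hindry and Pacheco \cite{HP}
showed that the limit points lie in $[0,1]$, and they predicted that
rare quadratic twists of a fixed elliptic curve have ratio near $0$.
The natural question is therefore whether the ratio is close to $1$
for \emph{most} abelian varieties in a family.

The limit $1$ has been established for a number of sequences, by
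Hindry-Pacheco, Griffon, de Wit, and Ulmer
\cite{HP,Griffon,GdW,GU,Ulmer}. These arise from Kummer,
Artin-Schreier, or Frobenius base change, and are very sparse. The
proofs use either a formula for the $L$-function in terms of classical
exponential sums, or Ulmer's $p$-adic invariant $\dim\sha(A)$. A
typical twist has no such formula, and $\dim\sha$ can vanish on an
entire twist family \cite[\S12]{Ulmer}.

We treat full twist families. Let $q$ be a power of an odd prime $p$
and let $A$ be an abelian variety of dimension $d$ over $K=\Fq(t)$.
Write $\DD_n$ for the set of monic squarefree $D\in\Fq[t]$ of degree
$n$ that are prime to the finite places of bad reduction, and $A_D$
for the twist of $A$ by $K(\sqrt D)$. Let $L^*(A_D)$ be the leading
coefficient of $L(A_D,s)$ as a series in $1-q^{1-s}$. Let $e(A)\le d$
be the number of irreducible constituents of
$H^1(A_{\overline K},\overline{\mathbb Q}_\ell)(1/2)$, counted with
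multiplicity, that carry a non-zero invariant alternating form.

\begin{thm}\label{thm:main}
For every $d$ there are constants $C,\delta>0$ with the following
property. Let $q$ be odd and let $A/\Fq(t)$ be a tamely ramified
abelian variety of dimension $d$. Then there are subsets
$\DD_n'\subset\DD_n$ with
$$\liminf_{n\to\infty}|\DD'_n|/|\DD_n|\ge1-Cq^{-\delta}$$
such that for all large $n$ and all $D\in\DD'_n$:
\begin{enumerate}
\item $\ord_{s=1}L(A_D,s)\le e(A)$;
\item $\log|L^*(A_D)|=O_A\left((\log n)^2\right)$;
\item if $\sha(A_D)$ is finite, as it is when $d=1$ or
$L(A_D,1)\neq0$, then with $H=H(A_D)$,
$$\BS(A_D)=1+O_A\left(\frac{(\log\log H)^2}{\log H}\right).$$
\end{enumerate}
\end{thm}

Tameness is automatic when $p>2d+1$. There is no hypothesis on the
monodromy of $A$, and $C$ and $\delta$ do not depend on its conductor.
In dimension one we obtain the following.

\begin{cor}
For every $\epsilon>0$ there is a $q_0$ such that, if $q\ge q_0$ and
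$p\ge5$, then every elliptic curve $E/\Fq(t)$ has a set of twists
$E_D$ of lower density at least $1-\epsilon$ along which $\sha(E_D)$
is finite and $\BS(E_D)\to1$.
\end{cor}

The obstacle to such a theorem is the analogue of a Siegel zero: a
zero of $L(A_D,s)$ that is exponentially close to $s=1$ without being
equal to it. Algebraic statistics control exact vanishing, as in the
work of Ellenberg-Landesman \cite{EL} and Koymans-Pagano-Shusterman
\cite{KPS}, but they do not see such a zero. The closest earlier
results concern quadratic Dirichlet $L$-functions over a large fixed
finite field. For these, Bergstr\"om-Diaconu-Petersen-Westerland
\cite{BDPW} and Miller-Patzt-Petersen-Randal-Williams \cite{MPPR}
computed moments by means of uniform twisted homological stability,
and Wang \cite{Wang} applied their work to ratios and low-lying zeros.
That is the setting of a constant $A$, and in that case
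Theorem~\ref{thm:main} can also be extracted from their work.

For general $A$ we prove stability only for a symmetric power of
arbitrary degree tensored with a short tensor power. This has a brief
proof, and we never need to compute the stable homology. It allows us
to average the coefficients of $1/L$ far beyond the range given by the
Riemann hypothesis. We then show that these coefficients suffice to
detect a zero near the center.

We do not prove that the exceptional set has density zero for fixed
$q$, and Theorem~\ref{thm:main} says nothing for small $q$. Nor do we
settle the prediction of Hindry and Pacheco. We do show that some
exceptions are unavoidable in part (3).

\begin{thm}\label{thm:small}
Let $E$ be a constant ordinary elliptic curve over $\Fq(t)$, $q$ odd.
There is a sequence of twists $E_D$, of rank zero and with finite
$\sha$, along which $H=H(E_D)\to\infty$ and
$$\BS(E_D)\le1-(2+o(1))\frac{\log\log\log H}{\log\log H}.$$
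\end{thm}

Section~\ref{s:prelim} fixes notation and describes a random model.
Section~\ref{s:top} contains the stability theorem, and
Section~\ref{s:avg} converts it into a statement about averages over
$\DD_n$. Section~\ref{s:zeros} bounds the frequency of zeros near the
center. Theorems~\ref{thm:main} and \ref{thm:small} are proved in
Sections~\ref{s:BS} and \ref{s:small}.

\section{Preliminaries}\label{s:prelim}
\subsection{Notation and definitions}
Put $k=\Fq$, fix a prime $\ell\ne p$, and identify
$\overline{\mathbb Q}_\ell$ with $\C$. Let $f\in k[t]$ be monic and
squarefree of degree $s$, and let $U=\A^1\setminus\{f=0\}$. Let
$\Conf_n(U)$ be the variety of monic squarefree polynomials of degree
$n$ prime to $f$, and put $\DD_n=\Conf_n(U)(k)$. We write
$\langle\cdot\rangle_n$ and $\Pr_n$ for average and proportion over
$\DD_n$. The Kummer sheaf attached to $\sqrt{D(t)}$ is denoted
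$\chi_D$. For a closed point $P$, $\chi_D(P)\in\{0,\pm1\}$ is the
quadratic character of $D$ modulo $P$.

Let $F$ be a lisse sheaf of rank $r$ on $U$ which is pure of weight
$0$ and everywhere tame. For $D\in\DD_n$ with $n\ge1$, the only
compactly supported cohomology of $F\otimes\chi_D$ is
$$H_c^1\left((U\setminus\{D=0\})_\kbar,F\otimes\chi_D\right)(1/2).$$
It has dimension $N=N(n)=r(n+s-1)$. Let $z_1,\dots,z_N$ be the
eigenvalues of Frobenius on it. By Deligne \cite{Deligne}, all of them
have absolute value $1$, except for at most $r(s+1)$ which have
absolute value at most $q^{-1/2}$.

Put $\Lambda(T)=\prod_j(1-z_jT)$. Write $p_m$, $h_a$, and $s_\lambda$
for the power sums, complete symmetric functions, and Schur functions
of the $z_j$. We regard them as functions of $D$. The trace formula
gives
\begin{equation}\label{eq:euler}
\frac1{\Lambda(T)}=\sum_{a\ge0}h_aT^a
=\exp\sum_{m\ge1}\frac{p_mT^m}m
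=\prod_{P\in U}\det\left(1-\chi_D(P)\,(T/\sqrt q)^{\deg P}\Fr_P\,\big|\,F\right).
\end{equation}
Replacing $F$ by its dual $F^\vee$ replaces these functions by their
complex conjugates.

\subsection{The random model}
Let $X_P$ be independent random variables indexed by the closed points
of $U$, where $X_P=0$ with probability $1/(q^{\deg P}+1)$ and
$X_P=\pm1$ with equal probabilities otherwise. Substituting $X_P$ for
$\chi_D(P)$ in \eqref{eq:euler} turns every polynomial $\Phi$ in the
$p_m$ and $\overline p_m$ into a random variable. For a \emph{fixed}
$\Phi$, the distribution of squarefree polynomials in residue classes
gives
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\langle\Phi\rangle_n=\EE\,\Phi.
\end{equation}

Separating the points of degree exactly $m$, we have
\begin{equation}\label{eq:pm}
p_m=-mq^{-m/2}\sum_{\deg P=m}X_P\tr(\Fr_P)+O_r(1).
\end{equation}
There are at most $q^m/m$ such points, and $\EE e^{tX_P}\le e^{t^2/2}$.
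Consider a finite sum $Z=\re\sum c_mp_m$, and put
$v^2=\sum m|c_m|^2$ and $w=\sum|c_m|$. Then for every integer $J\ge1$,
\begin{equation}\label{eq:gauss}
\EE e^Z\le e^{O_r(v^2+w)},\qquad
\left(\EE Z^{2J}\right)^{1/2J}\ll_r v\sqrt J+w.
\end{equation}

\section{Homological stability for symmetric powers}\label{s:top}
This section is topological. The argument follows the pattern of
Ellenberg-Venkatesh-Westerland \cite{EVW}, applied to relative
homology as in Randal-Williams \cite{RW}. The observation we add is
that it applies to a whole symmetric algebra at once.

\subsection{Statement}
Let $S$ be a closed rectangle with $s$ interior points removed, and
let $\beta$ be its bottom edge. Let $F$ be any complex local system of
rank $r$ on $S$. We also write $F$ for its fiber along $\beta$. The
space of $n$-point subsets $D$ of the interior of $S$ is aspherical,
and its fundamental group is the surface braid group $G_n$.

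Let $\chi_D$ be the rank one local system on $S\setminus D$ with
monodromy $-1$ around the points of $D$ and trivial monodromy around
the punctures, trivialized along $\beta$. Define $G_n$-modules
$$\mathcal H_n=H_1(S\setminus D;F\otimes\chi_D),\qquad
\widetilde{\mathcal H}_n=H_1(S\setminus D,\beta;F\otimes\chi_D).$$
For $n\ge1$ there is an exact sequence
\begin{equation}\label{eq:ses}
0\to\mathcal H_n\to\widetilde{\mathcal H}_n\to F\to0,
\end{equation}
with trivial action on $F$. Gluing a rectangle that contains one
marked point to the \emph{left} edge of $S$ defines compatible
stabilization maps on the groups and on these modules.

\begin{thm}\label{thm:stab}
Let $V_n=\Sym^a\mathcal H_n\otimes\mathcal H_n^{\otimes b}$. For every
$a\ge0$, the stabilization map
$H_i(G_{n-1},V_{n-1})\to H_i(G_n,V_n)$ is an isomorphism when
$$n\ge(2r+8)(i+r+b+2)+2b.$$
\end{thm}

\subsection{A ring of coinvariants}
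Let $E=\C\oplus E'$ with $E'$ of any finite dimension, and put
$T_n=\Sym(\widetilde{\mathcal H}_n\otimes E)$. This space is bigraded
by the degrees in the two summands of $E$, and its graded pieces are
finite-dimensional. We call the degree in $E'$ the \emph{length}.

For an unpunctured rectangle with $j$ marked points, the module
$\widetilde{\mathcal H}_j$ is $B_j\otimes F$. Here $B_j$ is the
unreduced Burau representation at $-1$ of the braid group $\Br_j$. The
corresponding symmetric algebra is $M^{\otimes j}$, where
$M=\Sym(F\otimes E)$. Glue such a rectangle to the \emph{right} edge
of $S$. By Mayer-Vietoris,
$$T_{n+j}=T_n\otimes M^{\otimes j}\quad\text{as $G_n\times\Br_j$-modules.}$$
Hence the coinvariants $R_j=(M^{\otimes j})_{\Br_j}$ form a graded
ring $R$, and $\bigoplus_nH_i(G_n,T_n)$ is a right $R$-module.

Let $\xi\in R_1$ be the class of $1\in M$. A new marked point can be
moved from the left edge to the right edge through a collar of the top
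edge. This motion meets neither $\beta$ nor the chains representing
$\widetilde{\mathcal H}_n$. It follows that $\xi$ is central in $R$,
and that stabilization on $H_i(G_n,T_n)$ is right multiplication by
$\xi$.

\begin{lemma}\label{lem:R}
If $j\ge2(r+b+3)$, every element of $R_j$ of length at most $b$ lies
in $R\xi^2$.
\end{lemma}

\begin{proof}
We first show that such an element lies in $R\xi$ when $j$ is odd and
$j\ge r+b+2$. For odd $j$ we have $B_j=B'\oplus\C w$. Here $w$ is the
invariant class of the boundary loop, and $B'$ is the first homology
of the hyperelliptic curve branched at the marked points and at
infinity. The image of $\Br_j$ is Zariski dense in $\mathrm{Sp}(B')$
\cite{ACampo}, so $\mathrm{Sp}(B')$ acts trivially on the
coinvariants.

The hyperplane $B_{j-1}\subset B_j$ is the kernel of a linear form
$\varphi$ which is non-zero on $B'$. As $g$ runs through
$\mathrm{Sp}(B')$, the forms $\varphi\circ g$ keep the same value on
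$w$ and restrict to every non-zero form on $B'$. Take at most $j-2$
vectors of $B_j$ whose components in $B'$ are linearly independent.
Some non-zero form on $B'$ takes any prescribed values on these
components, so some $g$ moves all the vectors into $B_{j-1}$.

Let $f_1,\dots,f_r$ be a basis of $F$. The part of $M^{\otimes j}$ of
length $b'\le b$ is spanned by the elements
$$\Big(\sum_{i=1}^rv_i\otimes f_i\Big)^a\prod_{i=1}^{b'}(v_{r+i}\otimes u_i),
\qquad v_i\in B_j,\quad u_i\in F\otimes E'.$$
By Zariski density, it suffices to use tuples $(v_i)$ whose components
in $B'$ are independent. Each such element is equivalent in $R_j$ to
an element of $M^{\otimes(j-1)}\otimes1$. This proves the first claim.

Now let $j\ge2(r+b+3)$, and let $j_0$ be the odd number in
$\{r+b+2,r+b+3\}$. Apply the claim to the first two factors of
$M^{\otimes j}=M^{\otimes j_0}\otimes M^{\otimes j_0}\otimes M^{\otimes(j-2j_0)}$,
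and use that $\xi$ is central.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $Z_i(n)=H_i(G_n,G_{n-1};T_n,T_{n-1})$ be the relative homology of
stabilization, with $Z_i(0)=H_i(G_0,T_0)$. Gluing on the left commutes
with gluing on the right, so $Z_i=\bigoplus_nZ_i(n)$ is a right
$R$-module. By the long exact sequence, it is an extension of the
kernel of $\xi$ on $H_{i-1}$ by the cokernel of $\xi$ on $H_i$.
Therefore $Z_i\,\xi^2=0$.

Put $\kappa=2r+8$. We prove by induction on $i$ that
\begin{equation}\label{eq:van}
\text{the part of $Z_i(n)$ of length $b$ is zero if $n\ge\kappa(i+1)+2b$.}
\end{equation}
Consider the complex of isotopy classes of systems of disjoint arcs
from a point of the right edge to distinct marked points. It is
$(n-2)$-connected \cite[Prop.~7.2]{HatcherWahl}. The group $G_n$ acts
transitively on the systems of $j$ arcs, with stabilizer $G_{n-j}$,
and stabilization on the left maps the complex for $n-1$ to the
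complex for $n$. The cone of the map of augmented chain complexes
gives a spectral sequence
$$E^1_{j,i}=Z_i(n-j)\otimes M^{\otimes j},\qquad 0\le j\le n.$$
It preserves length and converges to zero for $i+j\le n-1$. The
differential $E^1_{1,i}\to E^1_{0,i}$ is multiplication by $R_1=M$.

Suppose that $n'\ge\kappa i+2+2b'$. By induction, the terms
$E^1_{j,i+1-j}$ with $j\ge2$ vanish in level $n'$ and length $b'$, so
this multiplication is onto there. Hence $Z_i$ is generated over $R$
by elements whose level $n'$ and length $b'$ satisfy
$n'\le\kappa i+1+2b'$. An element in the range \eqref{eq:van} is a sum
of such generators multiplied by elements of $R_{n-n'}$ of length
$b-b'$. Since $n-n'>2(r+b-b'+3)$, Lemma~\ref{lem:R} shows that all
these products vanish. This proves \eqref{eq:van}.

Take $\dim E'\ge b$. For $b'\le b$, the module
$\Sym^{a'}\widetilde{\mathcal H}_n\otimes\widetilde{\mathcal H}_n^{\otimes b'}$
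is a direct summand of the part of $T_n$ of length $b'$. By
\eqref{eq:ses}, the Koszul complex
$\Sym^{a-\bullet}\widetilde{\mathcal H}_n\otimes\wedge^\bullet F$ is a
right resolution of $\Sym^a\mathcal H_n$. Tensoring it with
$(\widetilde{\mathcal H}_n\to F)^{\otimes b}$ gives a right resolution
of $V_n$ in degrees $0,\dots,r+b$. Its terms are sums of the modules
just mentioned, and it is compatible with stabilization. Thus the
relative homology of $V$ in degree $i$ vanishes for
$n\ge\kappa(i+r+b+1)+2b$. Applying this in degrees $i$ and $i+1$
proves the theorem.
\end{proof}

\section{Averages over twists}\label{s:avg}
We return to the setting of Section~\ref{s:prelim} and put
$c=1/(16r+36)$. A \emph{test function of level $n$} is a finite
expression
$$\Phi=\sum\gamma\,h_a\overline h_{a'}\,s_\lambda\overline s_\mu,
\qquad\gamma\in\C,\quad|\lambda|+|\mu|\le cn,$$
with no restriction on $a$ or $a'$. Its \emph{size} $\|\Phi\|_{n'}$ is
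obtained by replacing each $\gamma$ by $|\gamma|$ and evaluating each
symmetric function at $N(n')$ variables equal to $1$.

\begin{prop}\label{prop:avg}
Suppose that $q^{c/4}>3$. Then
$\langle\Phi\rangle_n=\EE\,\Phi+o(1)$ as $n\to\infty$, uniformly for
test functions of level $n$ which satisfy
$\|\Phi\|_{n'}\le q^{cn'/4}$ for all $n'\ge n$.
\end{prop}

Apply the construction of Section~\ref{s:prelim} to
$\mathbf F=F\oplus F^\vee$, with $D$ varying. This gives a sheaf
$\mathbf H$ on $\Conf_n(U)$ of weights $\le0$. A monomial
$h_a\overline h_{a'}s_\lambda\overline s_\mu$ is the trace function of
a direct summand $\mathbf V$ of
$\Sym^{a+a'}\mathbf H\otimes\mathbf H^{\otimes b}$, where
$b=|\lambda|+|\mu|$. Set
$$K_i(n)=H_c^{2n-i}\left(\Conf_n(U)_\kbar,\mathbf V\right)(n).$$
By \cite{Deligne}, $K_i(n)$ has weights $\le-i$.

We need stabilization to commute with Frobenius. Ellenberg and
Landesman \cite{EL} proved such a compatibility for Hurwitz spaces.
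Here a residue construction suffices.

\begin{lemma}\label{lem:frob}
We have $\sum_i\dim K_i(n)\ll_s3^n\operatorname{rank}\mathbf V$. If
$n$ is large in terms of $r$ and $i,b\le cn$, then
$K_i(n)\cong K_i(n+2)$ as Frobenius modules.
\end{lemma}

\begin{proof}
Let $m=a+a'+b$. Let $\mathcal X_n\subset\Conf_n(U)\times U^m$ be the
open set of $(D,t_1,\dots,t_m)$ with all $D(t_j)\ne0$. On it consider
the lisse sheaf $\GG_n=\bigotimes_j(\mathbf F\otimes\chi_D)(t_j)$. By
the K\"unneth formula, $K_i(n)$ is a direct summand of
$H_c^{2n+m-i}(\mathcal X_{n,\kbar},\GG_n)(n+m/2)$. The projector is
built from permutations of the $t_j$ and from the decomposition of
$\mathbf F$. All the maps below commute with it.

Lift $f$ to a monic polynomial over the Witt ring $W=W(\kbar)$, and
embed $W$ in $\C$. Since $F$ is tame, it lifts to $U_W$. After
ordering the roots of $D$, the scheme $\mathcal X_{n,W}$ becomes the
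complement of a hyperplane arrangement whose intersection poset is the
same in both fibers. It therefore has a compactification over $W$ with
relative normal crossings. The generic characteristic is zero, so
$\GG_n$ is tame along the boundary. Hence its cohomology over $W$,
over $\kbar$, and over $\C$ agree, and likewise for $\GG_n^\vee$
(\cite[XIII]{SGA1} and \cite[Th.\ finitude, Appendice]{SGA45}).

By duality, $K_i(n)$ is thus identified with $H_i(G_n,V_n)$, where
$V_n$ is a direct summand of a module as in Theorem~\ref{thm:stab} for
a local system of rank $2r$. Sorting configurations by the vertical
lines they meet gives the Fox-Neuwirth decomposition of
$\Conf_n(U)(\C)$ into $2^nn^{O(s)}$ open cells (compare \cite{ETW}).
This proves the bound on dimensions.

Let $\mathcal Y\subset\mathcal X_n\times\A^1_u$ be the open set on
which $1+u^2t^2$ does not vanish at the roots of $fD$ or at the $t_j$.
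It is smooth, and the divisor $u=0$ is $\mathcal X_n$. On the
complement $\mathcal Y^*$ of this divisor, define
$$\phi:\mathcal Y^*\to\mathcal X_{n+2},\qquad
(D,(t_j),u)\mapsto\left(D\cdot(t^2+u^{-2}),(t_j)\right).$$
Because $u^{-2}$ is a square, $\phi^*\GG_{n+2}$ is the twist of
$\GG_n$ by the square root of the unit $\prod_j(1+u^2t_j^2)$. It
therefore extends to a lisse sheaf on $\mathcal Y$ whose restriction
to $u=0$ is $\GG_n$. Write $(u)$ for the Kummer class of $u$. We
obtain a map
$$H^*(\mathcal X_{n+2},\GG_{n+2}^\vee)\to H^*(\mathcal X_n,\GG_n^\vee),
\qquad\alpha\mapsto\operatorname{Res}_{u=0}\left(\phi^*\alpha\cup(u)\right).$$
The construction is defined over $k$, so over $\kbar$ it commutes with
Frobenius. It is also defined over $W$, compatibly with both fibers.

Over $\C$, restrict to the locus where the roots of $fD$ and the $t_j$
lie in a large disc. This does not change the homotopy type of
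$\mathcal X_n$, and the product of this locus with a small $u$-disc
lies in $\mathcal Y$. The map is therefore, up to sign, pull-back
along $\phi$ at a fixed small $u\ne0$. That operation adds two marked
points outside the large disc. So, up to sign, our map is dual to the
twofold stabilization of Section~\ref{s:top}. Finally,
$$(4r+8)(i+2r+b+2)+2b\le n/2+O_r(1)$$
when $i,b\le cn$, so Theorem~\ref{thm:stab} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
Put $I(n)=q^{-n}\sum_{D\in\DD_n}\Phi(D)$. For a monomial, the trace
formula gives $I(n)=\sum_i(-1)^i\tr(\Fr\,|\,K_i(n))$. Let $n'\ge n$.
By Lemma~\ref{lem:frob}, the terms with $i\le cn'$ cancel in
$I(n'+2)-I(n')$. Hence
$$|I(n'+2)-I(n')|\ll3^{n'}q^{-cn'/2}\|\Phi\|_{n'+2}\ll\left(3q^{-c/4}\right)^{n'}.$$
The generating series of $|\DD_n|$ is
$(1-qT^2)(1-qT)^{-1}\prod_{P|f}(1+T^{\deg P})^{-1}$. So
$q^{-n}|\DD_n|=c_U+O(n^sq^{-n})$ for some $c_U>0$. Summing the
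differences over $n'=n,n+2,\dots$ and using \eqref{eq:limit}, we get
$I(n)=c_U\EE\,\Phi+o(1)$. Since
$|\langle\Phi\rangle_n|\le\|\Phi\|_n\le q^{n/4}$, we also have
$I(n)=c_U\langle\Phi\rangle_n+o(1)$.
\end{proof}

\subsection{Estimating sizes}
We measure a polynomial in the $p_m$ and $\overline p_m$ by expanding
it in the products $s_\lambda\overline s_\mu$. Its size is then
submultiplicative, because Littlewood-Richardson coefficients are
non-negative. With $N'=N(n')$ we have
\begin{equation}\label{eq:sizes}
\|h_a\|_{n'}\le\left(e(1+a/N')\right)^{N'},\qquad
\|p_m\|_{n'}\le(9N'/m)^m\quad(m\le N').
\end{equation}
The first is the usual bound for a binomial coefficient. For the
second, $p_m$ is the alternating sum of the hook Schur functions of
degree $m$. Its size is thus at most the coefficient of $T^m$ in
$((1+T)/(1-T))^{N'}$, and we evaluate at $T=m/2N'$. Note that
$(9N'/m)^m$ increases with $m$ for $m\le N'$.

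\section{Zeros near the central point}\label{s:zeros}
In this section $F$ is irreducible as a representation of the
arithmetic fundamental group of $U$. Put $\nu=2$ if $F$ has a non-zero
invariant alternating form, and $\nu=1$ otherwise.

\begin{thm}\label{thm:zeros}
There are constants $C,\delta>0$ depending only on $r$, and an integer
$\sigma\ge1$ depending only on $r$ and $q$, such that
$$\limsup_{n\to\infty}\ \Pr\nolimits_n\left(|1-z_j|\le\frac1{10\sigma n}
\text{ for at least $\nu$ indices $j$}\right)\le Cq^{-\delta}.$$
\end{thm}

We call $D$ \emph{exceptional} if it has the displayed property. For
such $D$, the function $1/\Lambda$ has $\nu$ poles near $1$, and this
makes a smoothed sum of the $h_a$ unusually large. That sum also
fluctuates by powers of $n$ because of the primes of small degree. We
cancel the fluctuation with a short polynomial, using devices from the
work of Soundararajan \cite{Sound}, Harper \cite{Harper}, and
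Radziwi\l\l-Soundararajan \cite{RS} on moments.

\subsection{Data}
Set
$$J=\lfloor\delta\log q\rfloor,\qquad\sigma=\lceil e^{C_0J}\rceil,\qquad
x=\sigma n,\qquad y=\lfloor cn/8J\rfloor.$$
At the end we choose first $C_0\ge1$ and then $\delta$, both in terms
of $r$. By enlarging $C$, we may assume that $J$ is large in terms of
$r$. Implied constants in this section depend only on $r$, and $n$ is
large in terms of all the data. In particular $N\le x/2$ and
$N/y\ll J$.

Carneiro and Vaaler \cite{CV} showed that there are numbers
$\kappa_m\in[0,1]$ such that
\begin{equation}\label{eq:CV}
\log|1-z|\le\frac{\log2}{y+1}-\re\sum_{m\le y}\frac{\kappa_mz^m}m
\end{equation}
for $|z|=1$. By subharmonicity this also holds for $|z|\le1$. The
difference of the two sides is non-negative on the circle and has mean
$\log2/(y+1)$. Its Fourier coefficients are bounded by its mean, so
$\kappa_m=1+O(m/y)$. Define
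$$S(\theta)=-\re\sum_{m\le y}\frac{\kappa_mp_me^{im\theta}}m.$$

For each $j\ge0$ with $y_j:=2^{-j}y\ge1$, let $S_j$ be the part of
$S(0)$ with $y_j/2<m\le y_j$, and let $k_j=2J(j+1)$. Put
$$G=\prod_j\ \sum_{i=0}^{k_j}\frac{(2S_j)^i}{i!}.$$
A Taylor polynomial of $e^t$ of even degree is positive, so $G>0$.
Taylor's formula gives
\begin{equation}\label{eq:G}
G\le e^{2S(0)}\Pi,\quad\text{where }\Pi=\prod_j\left(1+e^{-k_j}e^{8|S_j|}\right).
\end{equation}
It also gives $G\ge e^{2S(0)}\prod_j(1-e^{-k_j})\gg e^{2S(0)}$ when
$|S_j|\le k_j/20$ for all $j$.

Fix a smooth function $W_1$ that is supported in $[1/4,3]$ and equal
to $1$ on $[1/2,2]$. Define
$$B(\theta)=\sum_aW_1(a/x)h_ae^{ia\theta},\qquad
d\mu=xe^{-(x|\theta|)^{2/3}}d\theta,\qquad
Y=\int_{-\pi}^\pi|B(\theta)|^2\,d\mu.$$
Our test function will be $GY$. We call $D$ \emph{regular} if
$|S_j|\le k_j/20$ for all $j$ and
$$|S(\theta)-S(0)|\le J(1+y|\theta|)^{2/3}\quad\text{for all $|\theta|\le\pi$.}$$

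\begin{lemma}\label{lem:regular}
The proportion of $D\in\DD_n$ that are not regular is $O(e^{-J})$.
\end{lemma}

\begin{proof}
Let $Z=\re\sum_{m\le y}c_mp_m$ with $|c_m|\le2$. Then $Z^{2J}$ has
degree at most $2Jy\le cn$. By \eqref{eq:sizes}, its size at $n'\ge n$
is at most $(2y(9N'/y)^y)^{2J}\le J^{O(n')}$. So
Proposition~\ref{prop:avg} applies if $\delta$ is small, and the
moment bound in \eqref{eq:gauss} holds on $\DD_n$ up to $o(1)$.

For $Z=S_j$ we have $v,w\ll1$. By Markov's inequality, the first
condition fails for a proportion at most
$\sum_j\big(O(1)/(\sqrt J(j+1))\big)^{2J}\ll e^{-J}$.

Let $g(\theta)=S(\theta)-S(0)$, and let $I$ be one of the two
intervals on which $l\le y|\theta|\le l+1$, for an integer $l\ge0$.
The coefficients of $g(\theta)$ are $O(\min(1/m,|\theta|))$, so
$v^2,w\ll\log(2+l)$ on $I$. For $g'(\theta)/y$ we have $v,w\le1$.
Since
$$\sup_I|g|\le y\int_I\left(|g|+|g'|/y\right)d\theta,$$
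the $L^{2J}$ norm of $\sup_I|g|$ on $\DD_n$ is $O(\sqrt J\log(2+l))$.
The second condition therefore fails for a proportion at most
$$2\sum_{l\ge0}\left(\frac{O(\log(2+l))}{\sqrt J(1+l)^{2/3}}\right)^{2J}\ll e^{-J}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:lower}
If $D$ is regular and exceptional, then $GY\ge e^{-O(J)}(x/y)^{2\nu}$.
\end{lemma}

\begin{proof}
Say $|1-z_j|\le1/10x$ for $j\le\nu$, and put
$\Lambda_0(T)=\prod_{j>\nu}(1-z_jT)$. Then
$$\Lambda_0(T)\sum_ah_aT^a=\prod_{j\le\nu}(1-z_jT)^{-1}=:\sum_ab_aT^a.$$
For $a\le2x$, the coefficient $b_a$ is a sum of $(a+1)^{\nu-1}$
monomials, each within $1/5$ of $1$.

Fix a smooth function $W\ge0$, not identically zero and supported in
$[1,2]$, with $\int W(t)e^{-i\tau t}dt\ll e^{-|\tau|^{2/3}}$. A
Gevrey bump function of order less than $3/2$ has this property. Put
$\omega(\theta)=\sum_aW(a/x)e^{-ia\theta}$. By Poisson summation,
$|\omega(\theta)|\,d\theta\ll d\mu$ on $[-\pi,\pi]$.

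Since $\deg\Lambda_0\le x/2$, the $b_a$ with $x\le a\le2x$ involve
only the $h_{a'}$ with $x/2\le a'\le2x$. Therefore
$$x^\nu\ll\Big|\sum_aW(a/x)b_a\Big|
=\Big|\frac1{2\pi}\int_{-\pi}^\pi\Lambda_0(e^{i\theta})B(\theta)\omega(\theta)\,d\theta\Big|.$$
By the Cauchy-Schwarz inequality,
$x^{2\nu}\ll Y\int|\Lambda_0(e^{i\theta})|^2d\mu$.

Now sum \eqref{eq:CV} over $z=z_je^{i\theta}$ for $j>\nu$. The right
side of \eqref{eq:CV} is at least $-\log y-1$ at each of the $\nu$
omitted points, so
$$|\Lambda_0(e^{i\theta})|\le e^{O(J)}y^\nu e^{S(\theta)}.$$
As $D$ is regular and $2J(y/x)^{2/3}\le1/2$, it follows that
$$\int_{-\pi}^\pi|\Lambda_0(e^{i\theta})|^2d\mu
\le e^{O(J)}y^{2\nu}e^{2S(0)}\le e^{O(J)}y^{2\nu}G.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:upper}
In the random model, $\EE(GY)\ll(x/y)^{2\nu-1}$.
\end{lemma}

\begin{proof}
Let $\rho=e^{-1/x}$. Let $P_1(\theta)$ and $P_2(\theta)$ be the parts
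of the random Euler product \eqref{eq:euler} at $T=\rho e^{i\theta}$
with $\deg P\le y$ and with $y<\deg P\le3x$. Then $B$ is the
convolution of $P_1P_2$ with the kernel
$\sum_aW_1(a/x)\rho^{-a}e^{ia\theta}$. On $[-\pi,\pi]$ this kernel is
$O_l(x(1+x|\theta|)^{-l})$ for every $l$. By Cauchy-Schwarz and the
decay of $\mu$, it suffices to prove that
\begin{equation}\label{eq:goal}
\EE\left(G|P_1(\theta)P_2(\theta)|^2\right)\ll(x/y)^{2\nu-1}(2+y|\theta|)^{O(1)}.
\end{equation}
The variables $G|P_1|^2$ and $|P_2|^2$ are independent, and we treat
them separately.

The prime powers of degree greater than $y$ contribute $O(1)$ to
$\log|P_1|$. Hence
$$e^{2S(0)}|P_1(\theta)|^2\asymp\exp\Big(2\re\sum_{m\le y}c_mp_m\Big),\qquad
c_m=\frac{\rho^me^{im\theta}-\kappa_m}m\ll\min\Big(\frac1m,|\theta|+\frac1y\Big).$$
Here $v^2,w\ll\log(2+y|\theta|)$. By \eqref{eq:gauss}, the second
moment of this variable is at most $(2+y|\theta|)^{O(1)}$. By
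\eqref{eq:pm}, each $S_j$ is within $O(1)$ of a variable that depends
only on the primes with degree in the $j$-th block. Together with
\eqref{eq:gauss}, this gives
$\EE\,\Pi^2\le\prod_j(1+O(e^{-k_j}))\ll1$. From \eqref{eq:G} and
Cauchy-Schwarz we conclude that
$\EE(G|P_1(\theta)|^2)\le(2+y|\theta|)^{O(1)}$.

A prime of degree $m$ contributes to $\EE|P_2(\theta)|^2$ the factor
$$1+\rho^{2m}q^{-m}\left(|\tr(\Fr_P|F)|^2
+2\re\left(e^{2im\theta}\tr(\Fr_P|\wedge^2F)\right)\right)+O(q^{-2m}).$$
Let $\alpha$ and $\beta$ run over the eigenvalues of Frobenius on the
geometric coinvariants of $F\otimes F^\vee$ and of $\wedge^2F$
respectively. All have absolute value $1$. The trace formula and
\cite{Deligne} give
$$\log\EE|P_2(\theta)|^2\le\sum_{y<m\le3x}\frac{\rho^{2m}}m
\re\Big(\sum_\alpha\alpha^m+2\sum_\beta(\beta e^{2i\theta})^m\Big)+O(1).$$
Both representations are semisimple. By Schur's lemma, exactly one
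$\alpha$ equals $1$, the $\beta$ are distinct, and some $\beta$ equals
$1$ if and only if $\nu=2$.

We have $\sum_{m>y}\rho^{2m}/m\le\log(x/y)+O(1)$. By partial
summation, a term $\zeta^m$ with $\zeta$ bounded away from $1$
contributes $o(1)$ as $n\to\infty$. For each $\theta$, all but at most
one of the $\beta e^{2i\theta}$ are bounded away from $1$ in terms of
$F$. Thus $\EE|P_2(\theta)|^2\ll(x/y)^3$ in all cases. If $\nu=1$,
there is a $\theta_F>0$ such that $\EE|P_2(\theta)|^2\ll x/y$ for
$|\theta|\le\theta_F$. For $|\theta|>\theta_F$ and large $n$, the
extra factor $(x/y)^2$ is at most $y|\theta|$. This proves
\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
The polynomial $G$ has degree at most $\sum_jk_jy_j\le8Jy\le cn$. By
\eqref{eq:sizes}, for $n'\ge n$,
$$\log\|G\|_{n'}\le\sum_j\left(2+k_jy_j\log(9N'/y_j)\right)\ll n'\log J.$$
The function $Y$ is a combination of $O(x^2)$ products
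$h_a\overline h_{a'}$ with $a,a'\le3x$ and bounded coefficients. So
$GY$ is a test function of level $n$, and
$\log\|GY\|_{n'}\ll C_0Jn'$.

If $\delta$ is small in terms of $C_0$ and $r$, then
Proposition~\ref{prop:avg} and Lemma~\ref{lem:upper} give
$\langle GY\rangle_n\ll(x/y)^{2\nu-1}$. Since $GY\ge0$,
Lemma~\ref{lem:lower} shows that the proportion of regular exceptional
$D$ is at most $e^{O(J)}y/x\le e^{O(J)}/\sigma$. The implied constant
does not depend on $C_0$, so we may choose $C_0$ to make this at most
$e^{-J}$. By Lemma~\ref{lem:regular}, the proportion of all
exceptional $D$ is $O(e^{-J})=O(q^{-\delta})$.
\end{proof}

\section{Special values and the Brauer-Siegel ratio}\label{s:BS}
We keep the notation of Section~\ref{s:zeros}, but implied constants
may now depend on $F$ and $q$. Put $\Lambda^*=\prod_{z_j\ne1}(1-z_j)$.

\begin{prop}\label{prop:value}
For all non-exceptional $D\in\DD_n$ outside a set of proportion
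$o(1)$, the polynomial $\Lambda$ vanishes at $T=1$ to order at most
$\nu-1$, and $\big|\log|\Lambda^*|\big|\le(\log n)^2$.
\end{prop}

\begin{proof}
The bound on the order holds by definition. Suppose that $D$ is not
exceptional and that $|1-z_j|\le1/10x$. Then $\nu=2$, the index $j$ is
unique, and $|z_j|=1$ for large $n$. As $F\cong F^\vee$, the
polynomial $\Lambda$ is real, so $z_j=1$. Thus every $z_j\ne1$
satisfies $|1-z_j|>1/10x$.

Let $u=2(\log n)/y$, $\varrho=e^{-u}$, and
$\eta=(1-\varrho)^2/\varrho$. For $|z|=1$ we have
$|1-\varrho z|^2=\varrho(|1-z|^2+\eta)$, and hence
$$\log|1-z|=\log|1-\varrho z|+\tfrac u2-\tfrac12\log(1+t),\qquad t=\eta/|1-z|^2.$$
If $|1-z|>1/10x$, then $t\ll(\log n)^2$, so
$\log(1+t)\ll(\log\log n)\,t/(1+t)$. Moreover
$$\frac t{1+t}=\frac{(1-\varrho)^2}{|1-\varrho z|^2}
\ll u\Big(1+2\re\sum_{m\ge1}\varrho^mz^m\Big).$$

Now sum over the $z_j\ne1$. A possible eigenvalue $1$ and the
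eigenvalues inside the unit circle cause an error $O(\log n)$. The
terms with $m>y$ are negligible, because $\varrho^y=n^{-2}$. We obtain
$$\big|\log|\Lambda^*|\big|\ll\log n+\Big|\sum_{m\le y}\frac{\varrho^mp_m}m\Big|
+u\log\log n\,\Big(N+\Big|\sum_{m\le y}\varrho^mp_m\Big|\Big).$$
By the moment bound in the proof of Lemma~\ref{lem:regular}, the two
sums have mean absolute values $O(\log n)$ and $O(y)$ on $\DD_n$. So
the right side has mean $O(\log n\log\log n)$, and Markov's inequality
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U\subset\A^1$ be the locus of good reduction of $A$. Let $F$ run
over the irreducible constituents of
$H^1(A_{\overline K},\overline{\mathbb Q}_\ell)(1/2)$. There are at
most $2d$ of them, and each is tame and pure of weight $0$. Let
$\DD'_n$ be the set of $D$ that satisfy the conclusion of
Proposition~\ref{prop:value} for every $F$. By
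Theorem~\ref{thm:zeros}, it has the required density.

The functions $L(A_D,s)$ and $\prod_F\Lambda_F(q^{1-s})$ differ only
by the Euler factors at places outside $U$. At $s=1$ these factors are
bounded away from $0$ and $\infty$, uniformly in $D$. This proves (1)
and (2).

The Mordell-Weil rank is at most the order of vanishing, and equality
is equivalent to the finiteness of $\sha$ \cite{KT}. So $\sha(A_D)$ is
finite if $L(A_D,1)\ne0$. For an elliptic curve of analytic rank $1$,
equality follows from the Gross-Zagier formula over function fields
\cite{Qiu}. By (1), this covers all of $\DD_n'$ when $d=1$. Whenever
$\sha(A_D)$ is finite, we have \cite{KT}
\begin{equation}\label{eq:BSD}
\Reg(A_D)\,|\sha(A_D)|=L^*(A_D)\,H(A_D)\,
\frac{|A_D(K)_{tor}|\,|\hat A_D(K)_{tor}|}{q^d\,\tau(A_D)},
\end{equation}
where $\tau$ is the product of the local Tamagawa numbers.

It remains to estimate the last factor. At a place dividing $D$, the
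variety $A_D$ is a tamely ramified quadratic twist of one with good
reduction. Its reduction is purely additive, with geometric component
group of order $4^d$. At each place outside $U$, only finitely many
local twists occur. Hence $\log H(A_D)=\frac12dn\log q+O(1)$, and
$\log\tau(A_D)$ is bounded by a constant times the number of prime
factors of $D$. That number has mean $O(\log n)$. After removing a
proportion $o(1)$ from $\DD_n'$, we may assume that it is at most
$(\log n)^2$.

The prime-to-$p$ torsion injects into the component group at a place
dividing $D$. There is $p$-torsion only if $\chi_D$ occurs in the
finite module $A(K^{sep})[p]$, and this happens for finitely many $D$.
The same remarks apply to $\hat A$. So \eqref{eq:BSD} and (2) give
$$\log\left(\Reg(A_D)|\sha(A_D)|\right)=\log H(A_D)+O\left((\log n)^2\right),$$
which is (3).
\end{proof}

\section{Twists with small special value}\label{s:small}
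Griffon showed that the ratio tends to $1$ for certain twists of a
constant ordinary curve by supersingular curves (see
\cite[\S12]{Ulmer}). In a related family, Griffon and Ulmer
\cite[\S11]{GU} bounded the error by a quantity of the order appearing
in Theorem~\ref{thm:small}. We show that an error of this order does
occur.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $Q=q^l$, $D=t^Q+t$, and $g=(Q-1)/2$. The polynomial $D$ maps
$\mathbb F_{Q^2}$ onto $\mathbb F_Q$, whose elements are squares in
$\mathbb F_{Q^2}$. So the genus $g$ curve $w^2=D(t)$ has
$2Q^2-Q+1=Q^2+1+2gQ$ points over $\mathbb F_{Q^2}$, and it attains the
Weil bound.

Take $F$ trivial and $U=\A^1$ in Section~\ref{s:prelim}. The $2g$
eigenvalues then satisfy $z_j^{2l}=-1$. We have $|p_m|\le q^{m/2}$ and
$p_{2l-m}=-\overline p_m$. Hence each root $\zeta$ of $T^{2l}+1$
occurs among the $z_j$ with multiplicity
$$\frac1{2l}\Big(2g+\sum_{m=1}^{2l-1}p_m\zeta^{-m}\Big)=\frac gl+O\Big(\frac{\sqrt Q}l\Big).$$
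It follows that $\Lambda(T)=(1+T^{2l})^{b}\Lambda_1(T)$, where
$b=(1+o(1))g/l$ and $\deg\Lambda_1=O(\sqrt Q)$.

Let $\gamma\sqrt q$ be a Frobenius eigenvalue of the curve over $\Fq$
from which $E$ arises. It is ordinary, so $\gamma$ is not a root of
unity, and $L(E_D,1)=|\Lambda(\gamma)|^2\ne0$. Thus $E_D$ has rank
zero and finite $\sha$. By the inhomogeneous approximation theorem
\cite[Thm.~440]{HardyWright}, there are infinitely many $l$ with
$|1+\gamma^{2l}|\le6\pi/l$. For these,
$$\log L(E_D,1)\le-(2+o(1))\,g\,\frac{\log l}l.$$
In \eqref{eq:BSD} the torsion is bounded, $\tau\ge1$, and $H=q^{g+1}$.
Therefore
$$\BS(E_D)\le1-(2+o(1))\frac{\log l}{l\log q}.$$
Since $\log\log H=l\log q+O(1)$, the theorem follows.
\end{proof}

\end{document}
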